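\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{\rm mod}\,\,#1)}
\DeclareMathOperator{\mes}{mes}
\def\bfb{{\mathbf b}} \def\bfc{{\mathbf c}} \def\bfe{{\mathbf e}}
\def\bfh{{\mathbf h}} \def\bfn{{\mathbf n}} \def\bfw{{\mathbf w}}
\def\calA{{\mathcal A}} \def\calB{{\mathcal B}} \def\calC{{\mathcal C}}
\def\dbF{{\mathbb F}} \def\dbZ{{\mathbb Z}}
\def\gra{{\mathfrak a}} \def\grb{{\mathfrak b}}
\def\grB{{\mathfrak B}} \def\grC{{\mathfrak C}} \def\grE{{\mathfrak E}}
\def\grN{{\mathfrak N}} \def\grY{{\mathfrak Y}}
\def\alp{{\alpha}} \def\bfalp{{\boldsymbol \alpha}}
\def\bet{{\beta}} \def\gam{{\gamma}} \def\del{{\delta}}
\def\lam{{\lambda}} \def\Lam{{\Lambda}} \def\sig{{\sigma}}
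\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Discrete restriction for sums of two cubes]{Discrete restriction for sums of
two cubes\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the expected fifth moment estimate for exponential sums over the surface
$(x,y,x^3+y^3)$ with arbitrary complex weights. This answers a question of Br\"udern and
Wooley, and determines all moments up to a factor $X^\eps$, a factor that is removed beyond
the fifth. An essentially scale-invariant $L^{10}_tL^5_x$ estimate for the periodic Airy
equation follows.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the exponential sum
\begin{equation}\label{1.1}
F(\bfalp;\gra)=\sum_{|x|,|y|\le X}\gra_{x,y}\,e\bigl(\alp(x^3+y^3)+\bet x+\gam y\bigr),
\end{equation}
in which $\bfalp=(\alp,\bet,\gam)$ and the $\gra_{x,y}$ are complex numbers. Write
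$$I_s(\gra)=\int_{[0,1)^3}|F(\bfalp;\gra)|^s\d\bfalp\quad\text{and}\quad
\|\gra\|^2=\sum_{x,y}|\gra_{x,y}|^2.$$
Br\"udern and Wooley \cite{BW} counted the integral points on a sliced cubic hypersurface in
ten variables, and found major and minor arc integrals of comparable size. They deduced that
when $\gra$ is the indicator function of $[1,X]^2$, one has
\begin{equation}\label{1.2}
I_s(\gra)\asymp X^s+X^{2s-5}.
\end{equation}
They went on to ask for a version of this upper bound with general weights. Our main result
supplies it.

\begin{theorem}\label{theorem1.1}
Suppose that $\gra_{x,y}=0$ whenever $x+y=0$. Then
\begin{align}
I_s(\gra)&\ll X^\eps\|\gra\|^s\qquad\quad (0<s\le 5),\label{1.3}\\
I_s(\gra)&\ll X^{s-5}\|\gra\|^s\qquad (s>5).\label{1.4}
\end{align}
\end{theorem}

The hypothesis holds automatically for sums over $1\le x,y\le X$. It cannot be omitted, since
weights on the line $x+y=0$ produce a linear exponential sum. By (\ref{1.2}), the bound
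(\ref{1.4}) is best possible, and the range of $s$ in (\ref{1.3}) cannot be extended.

The decoupling theory of Bourgain and Demeter \cite{BD} is concerned with curvature, and for
surfaces in three dimensions its critical exponent is $4$. As is noted in \cite{BW}, it leads
to (\ref{1.3}) for $s\le 4$ when the variables are positive. Together with the trivial
estimate, this misses the fifth moment by a factor $X$. The exponent $4$ is optimal for the
paraboloid, so any further progress must use the arithmetic of the cubes. Henriot and Hughes
\cite{HH} studied the hypersurfaces defined by sums of $k$-th powers, obtaining estimates for
large exponents and for the set on which the sum is large. The argument of \cite{BW} relies on
a count of solutions in a full box, and does not accommodate weights measured in $\ell^2$. A
similar gap between weighted and unweighted estimates is discussed in \cite[\S7]{Woo}.

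Theorem \ref{theorem1.1} has consequences in one variable.

\begin{corollary}\label{corollary1.2}
Suppose that $2<r\le 5$ and $3/p+1/r=1/2$. Then for all complex numbers $\grb_x$, one has
$$\int_0^1\biggl(\int_0^1\biggl|\sum_{|x|\le X}\grb_xe(\alp x^3+\bet x)\biggr|^r\d\bet
\biggr)^{p/r}\d\alp\ll X^\eps\biggl(\sum_{|x|\le X}|\grb_x|^2\biggr)^{p/2}.$$
\end{corollary}

These are Strichartz estimates for the periodic Airy equation. They lie on the scaling line,
and the choice $\grb_x=1$ shows that $p$ cannot be increased. The same line contains the point
$p=r=8$, the subject of a conjecture of Bourgain \cite{Bou93}. For $p=r$ and weights in
$\ell^2$, the expected bound was proved by Bourgain for $p\le 6$, and by Hughes and Wooley
\cite{HW} for $p\ge 10$. Recent progress between these exponents is due to Lai and Wu
\cite{LW} and to Maldague \cite{Mal}. Our method does not reach Bourgain's conjecture, nor
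does it remove the factor $X^\eps$ from (\ref{1.3}).

One also obtains square-root cancellation, over arbitrary sets, for relatives of the system
considered in \cite{BW}.

\begin{corollary}\label{corollary1.3}
Let $c_1,\ldots,c_{10}$ be non-zero integers, and let $\calA\subseteq[-X,X]\cap\dbZ$. Then the
system
$$\sum_{i=1}^{10}c_ix_i^3=\sum_{i=1}^5c_ix_i=\sum_{i=6}^{10}c_ix_i=0$$
has $O(X^\eps|\calA|^5)$ solutions with all $x_i\in\calA$.
\end{corollary}

Our starting point is an arithmetic form of the high-low method of Guth, Maldague and Wang
\cite{GMW}. A large value of $F$ forces a large value of a square function formed from residue
classes. The frequencies of this square function are differences of points on the surface,
and most of these have few representations. The exceptions come from pairs of points in the
same row or column of the matrix $\gra$. Their contribution is not an error term, for it
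contains the whole of Corollary \ref{corollary1.2}. We treat it through the singular value
decomposition of $\gra$. When $J$ equal singular values are present, separating $x$ from $y$
costs a factor $J^{1/2}$, but the resulting one-dimensional means fluctuate less. That
orthonormality brings such a gain is familiar from work of Frank, Lewin, Lieb and Seiringer
\cite{FLLS}. Here the gain matches the cost exactly, once popular differences have been
separated from unpopular ones. Our use of the energy on lines of constant $\alp$ is close to an
argument of Maldague \cite[\S5]{Mal}, who treats a single sum.

The corollaries are deduced in \S2. In \S3 we reduce to matrices with equal singular values and
select a chain of moduli. Two mean values over residues are estimated in \S4, and the
one-dimensional means are studied in \S5. The rows and columns are disposed of in \S6. We deal
with what remains in \S7, thereby proving (\ref{1.3}), and in \S8 we deduce (\ref{1.4}).

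We may and do suppose that $X$ is a large integer. Statements involving $\eps$ are claimed for
every $\eps>0$. Implicit constants may depend on $\eps$, on the exponents, and on the parameter
$\del$ of \S3, but never on the weights. As usual, $e(z)=e^{2\pi iz}$ and $e_q(z)=e(z/q)$.
Measures and unlabelled integrals refer to the unit cube of the appropriate dimension.

\section{The corollaries}
Let $f(\alp,\bet)$ denote the sum in Corollary \ref{corollary1.2}. By Minkowski's inequality
and symmetry, we may suppose that $\grb_x=0$ for $x\le 0$. With $\gra_{x,y}=\grb_x\grb_y$, one
has
$$\int\biggl(\int|f(\alp,\bet)|^5\d\bet\biggr)^2\d\alp=I_5(\gra),$$
so the case $(p,r)=(10,5)$ follows from (\ref{1.3}). Since
$\int|f|^2\d\bet=\sum|\grb_x|^2$ for every $\alp$, the other cases follow by H\"older's
inequality in $\bet$.

Now let $\grb$ be the indicator function of $\calA$, and put
$M(\alp)=(\int|f(\alp,\bet)|^5\d\bet)^{1/5}$. By orthogonality and H\"older's inequality, the
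number of solutions in Corollary \ref{corollary1.3} is at most
$$\int M(c_1\alp)\cdots M(c_{10}\alp)\d\alp\le\int M(\alp)^{10}\d\alp\ll X^\eps|\calA|^5.$$

\section{Preparatory reductions}
It suffices to prove (\ref{1.3}) for $s=5$. We split the sum into four quadrants and change the
signs of $\alp,\bet,\gam$ as needed. Thus we fix $\sig=\pm1$, and put
$$C(x,y)=x^3+\sig y^3,\qquad \calB=\{(x,y)\in\dbZ^2\cap[0,X]^2:C(x,y)\ne0\}.$$
Until the end of \S7, a matrix is indexed by $0\le x,y\le X$, and we write
$$F(\bfalp;\gra)=\sum_{(x,y)\in\calB}\gra_{x,y}\,e\bigl(\alp C(x,y)+\bet x+\gam y\bigr).$$
Any entries of $\gra$ omitted from this sum lie on the diagonal. Let $\grC$ be the least number
such that $\int|F(\bfalp;\gra)|^5\d\bfalp\le\grC\|\gra\|^5$ for all matrices $\gra$. Our task
is to show that $\grC\ll X^\eps$.

We call $\gra$ {\it balanced of rank $J$} when
\begin{equation}\label{3.1}
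\gra_{x,y}=J^{-1/2}\sum_{j=1}^Ju_j(x)v_j(y),
\end{equation}
where $u_1,\ldots,u_J$ and $v_1,\ldots,v_J$ are orthonormal systems. In this case
$\|\gra\|=1$.

\begin{lemma}\label{lemma3.1}
One has $\grC\ll(\log X)^{5/2}\sup_\gra\int|F(\bfalp;\gra)|^5\d\bfalp$, where the supremum is
over balanced matrices.
\end{lemma}

\begin{proof}
Any matrix has a singular value decomposition $\gra_{x,y}=\sum_j\tau_ju_j(x)v_j(y)$, with
$\tau_1\ge\ldots\ge\tau_{X+1}\ge\tau_{X+2}=0$ and $\sum\tau_j^2=\|\gra\|^2$. It is therefore a
linear combination of balanced matrices with non-negative coefficients
$(\tau_J-\tau_{J+1})J^{1/2}$. The sum of these coefficients is
$$\sum_j\tau_j\bigl(j^{1/2}-(j-1)^{1/2}\bigr)\le\sum_j\tau_jj^{-1/2}\ll
\|\gra\|(\log X)^{1/2},$$
and the lemma follows from Minkowski's inequality.
\end{proof}

Henceforth $\gra$ is given by (\ref{3.1}), and $F=F(\bfalp;\gra)$. Define
$$f_j(q,c)=\sum_{x\equiv c\mmod q}u_j(x)e(\alp x^3+\bet x),\quad
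g_j(q,c)=\sum_{y\equiv c\mmod q}v_j(y)e(\sig\alp y^3+\gam y),$$
and introduce the means
$$U_q(\alp,\bet)=\frac1J\sum_{j=1}^J\sum_{c=1}^q|f_j(q,c)|^2,\qquad
V_q(\alp,\gam)=\frac1J\sum_{j=1}^J\sum_{c=1}^q|g_j(q,c)|^2.$$
We abbreviate $U_1$ and $V_1$ to $U$ and $V$. Both are at most $X+1$, and
$\int U\d\bet=\int V\d\gam=1$ for every $\alp$.

\begin{lemma}\label{lemma3.2}
One has
\begin{equation}\label{3.2}
|F|^2\le2J(UV+1).
\end{equation}
Moreover, for every natural number $q$,
\begin{equation}\label{3.3}
\sum_{x=0}^X\sum_{c=1}^q\biggl|\sum_{\substack{y\equiv c\mmod q\\ (x,y)\in\calB}}
\gra_{x,y}e(\sig\alp y^3+\gam y)\biggr|^2\le2V_q+2.
\end{equation}
The corresponding sum with the roles of $x$ and $y$ exchanged is at most $2U_q+2$.
\end{lemma}

\begin{proof}
With the omitted entries restored, the sum $F$ becomes $J^{-1/2}\sum_jf_j(1,1)g_j(1,1)$, which
is at most $(JUV)^{1/2}$ in modulus. The omitted entries contribute at most
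$\sum_x|\gra_{x,x}|\le J^{1/2}$, and (\ref{3.2}) follows. Likewise, with these entries
restored, the inner sum in (\ref{3.3}) is $J^{-1/2}\sum_ju_j(x)g_j(q,c)$, and by orthonormality
the left hand side is then $V_q$. Each row loses at most one entry, and
$\sum_x|\gra_{x,x}|^2\le1$. This proves (\ref{3.3}), and the last assertion is symmetric.
\end{proof}

Next put
$$\rho(x,x')=\frac1J\sum_{j=1}^Ju_j(x)\overline{u_j(x')}\quad\text{and}\quad
r(h)=\sum_x|\rho(x+h,x)|^2,$$
and define $r'(h)$ in the same way from the $v_j$. Orthonormality gives
\begin{equation}\label{3.4}
\sum_hr(h)=\sum_hr'(h)=1/J.
\end{equation}
Fix a small positive number $\del$, and put $P=X^\del$ and $m=\lfloor1/\del\rfloor+1$. Given
distinct primes $p_1,\ldots,p_m$ in $(P,2P]$, write $q_i=p_1\cdots p_i$. Thus $q_0=1$ and
$q_m>X$.

\begin{lemma}\label{lemma3.3}
The primes $p_1,\ldots,p_m$ may be chosen so that
\begin{equation}\label{3.5}
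\sum_{\substack{h\ne0\\ q_i\mid h}}\bigl(r(h)+r'(h)\bigr)\ll\frac{X^\eps}{Jq_i}\qquad
(0\le i\le m)
\end{equation}
and
\begin{equation}\label{3.6}
\sum_{\substack{\bfn\in\calB\\ (C(\bfn),q_m)>1}}|\gra_\bfn|^2\ll\frac{\log P}{P}.
\end{equation}
\end{lemma}

\begin{proof}
Choose the $m$-tuple of distinct primes uniformly at random. A non-zero integer of modulus at
most $2X^3$ has $O(1)$ prime divisors exceeding $P$. Hence a given $h$ with $0<|h|\le X$ is
divisible by $q_i$ with probability $O((P^{-1}\log P)^i)$. Similarly, for a given
$\bfn\in\calB$, one has $(C(\bfn),q_m)>1$ with probability $O(P^{-1}\log P)$. In view of
(\ref{3.4}), all $m+2$ bounds hold in expectation. By Markov's inequality they hold
simultaneously for some choice of the primes.
\end{proof}

We fix such a choice until the end of \S7.

\section{Two complete mean values}
Both estimates in this section are first proved for a prime modulus. To pass to products of
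primes, we use a standard consequence of Minkowski's integral inequality: when $1\le t\le4$,
the norm from $\ell^t$ to $L^4$ of a tensor product of operators is at most the product of
their norms. The Chinese Remainder Theorem provides the tensor structure. Throughout this
section $q=q_i$ for some $0\le i\le m$.

\begin{lemma}\label{lemma4.1}
For all complex numbers $z_c$, one has
$$q^{-2}\sum_{a,b=1}^q\biggl|\sum_{c=1}^qz_ce_q(ac^3+bc)\biggr|^4\le
3^m\biggl(\sum_{c=1}^q|z_c|^2\biggr)^2.$$
\end{lemma}

\begin{proof}
Let $p>3$ be prime, and note the identity
\begin{equation}\label{4.1}
4\bigl(x^3+(w-x)^3\bigr)=w^3+3w(2x-w)^2.
\end{equation}
If $c_1+c_2\ne0$ in $\dbF_p$, then $c_1+c_2$ and $c_1^3+c_2^3$ determine the set $\{c_1,c_2\}$.
By orthogonality, the mean value modulo $p$ is therefore at most
$$2\biggl(\sum_c|z_c|^2\biggr)^2+\biggl|\sum_cz_cz_{-c}\biggr|^2\le
3\biggl(\sum_c|z_c|^2\biggr)^2.$$
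Now take tensor products with $t=2$.
\end{proof}

The next lemma is the analogue for our surface of an estimate of Mockenhaupt and Tao \cite{MT}
for the paraboloid.

\begin{lemma}\label{lemma4.2}
Let $\calC\subseteq(\dbZ/q\dbZ)^2$, and suppose that $(C(\bfc),q)=1$ for all $\bfc\in\calC$.
Then for all complex numbers $z_\bfc$, one has
$$q^{-3}\sum_{a,b_1,b_2=1}^q\biggl|\sum_{\bfc\in\calC}z_\bfc
e_q\bigl(aC(\bfc)+\bfb\cdot\bfc\bigr)\biggr|^4\ll
X^\eps|\calC|^{1/2}\biggl(\sum_{\bfc\in\calC}|z_\bfc|^2\biggr)^2.$$
\end{lemma}

\begin{proof}
Replacing $y$ by $\sig y$, we may suppose that $\sig=1$. Let $p>3$ be prime, and consider first
a set $\calC\subseteq\dbF_p^2$ of $n$ points on which $C$ does not vanish. We claim that there
are at most $8n^{5/2}$ quadruples of points $\bfc_k=(x_k,y_k)\in\calC$ with
\begin{equation}\label{4.2}
\bfc_1+\bfc_2=\bfc_3+\bfc_4,\qquad C(\bfc_1)+C(\bfc_2)=C(\bfc_3)+C(\bfc_4).
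\end{equation}
Put $\bfw=\bfc_1+\bfc_2$. By (\ref{4.1}), the point $\bfc_3$ satisfies
\begin{equation}\label{4.3}
w_1(2x-w_1)^2+w_2(2y-w_2)^2=w_1(2x_1-w_1)^2+w_2(2y_1-w_2)^2.
\end{equation}
At most $n^2$ quadruples have $\bfw=\mathbf0$. If $w_1=0$ and $w_2\ne0$, then $y_3=y_1$ or
$y_4=y_1$. In the former case $\bfc_2=(-x_1,y_4)$ and $\bfc_3=(-x_4,y_1)$, so that $\bfc_1$ and
$\bfc_4$ determine the quadruple. By symmetry, at most $5n^2$ quadruples have $w_1w_2=0$.

Now fix $\bfc_1$. The choices of $\bfc_2$ with $w_1w_2\ne0$ give at most $n$ conics
(\ref{4.3}). We show that two of them, belonging to distinct $\bfw$ and $\bfw'$, share at most
four points of $\calC$. Over $\overline\dbF_p$, the conic belonging to $\bfw$ is either
irreducible with unique centre $\bfw/2$, or a pair of lines through $\bfw/2$ whose directions
$\bfe$ satisfy
\begin{equation}\label{4.4}
w_1e_1^2+w_2e_2^2=0.
\end{equation}
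A common component must therefore be a line, of direction $\bfe$ say. Then $\bfw-\bfw'$ is a
non-zero multiple of $\bfe$, and on subtracting the two relations (\ref{4.4}) we find that
$C(\bfe)=0$. Thus $\bfe$ and $\bfw$ satisfy the same non-trivial linear equation (\ref{4.4}),
and so they are proportional. The line consequently passes through the origin, and $C$ vanishes
on it. Common components therefore avoid $\calC$, and our assertion follows from B\'ezout's
theorem.

Let $k(\bfc)$ be the number of these conics passing through $\bfc$. Then
$\sum_{\bfc\in\calC}k(\bfc)^2\le5n^2$, and Cauchy's inequality gives
$\sum_{\bfc\in\calC}k(\bfc)\le3n^{3/2}$. Summing over $\bfc_1$ confirms the claim.

Next let $z$ be supported on the points of $\dbF_p^2$ with $C\ne0$, and suppose that
$\sum|z_\bfc|^{8/5}=1$. At most $(2/\tau)^{8/5}$ coefficients satisfy
$\tau/2<|z_\bfc|\le\tau$. By orthogonality and the claim, their contribution to the exponential
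sum has fourth moment $O(1)$. The coefficients with $|z_\bfc|\le p^{-2}$ contribute at most $1$
pointwise. Summing over dyadic values of $\tau$, we see that the norm from $\ell^{8/5}$ to
$L^4$ is $O(\log p)$. Hence the corresponding norm modulo $q$ is $O((\log X)^m)$. The lemma
follows, since H\"older's inequality gives $\|z\|_{8/5}\le|\calC|^{1/8}\|z\|_2$.
\end{proof}

\section{The one-dimensional means}
The results of this section are stated for $U$. They hold for $V$ with the same proofs. When
$h\ne0$, put
$$G_h(\alp)=\sum_x\rho(x+h,x)e\bigl(\alp((x+h)^3-x^3)\bigr).$$
Since $\sum_x\rho(x,x)=1$, we have
\begin{equation}\label{5.1}
U_q(\alp,\bet)-1=\sum_{\substack{h\ne0\\ q\mid h}}G_h(\alp)e(\bet h).
\end{equation}

\begin{lemma}\label{lemma5.1}
One has $\int|G_h|^2\d\alp=r(h)$. Moreover, for all real numbers $\omega_h$,
$$\int\biggl(\sum_{h\ne0}\omega_h\bigl(|G_h(\alp)|^2-r(h)\bigr)\biggr)^2\d\alp\ll
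X^\eps\sum_{h\ne0}\omega_h^2r(h)^2.$$
\end{lemma}

\begin{proof}
On expanding $|G_h|^2$, the term indexed by $x$ and $x'$ has frequency
$3h(x-x')(x+x'+h)$. Here $x$, $x'$, $x+h$ and $x'+h$ are non-negative and $h\ne0$, so that
$x+x'+h>0$. The frequency therefore vanishes only when $x=x'$, and these terms sum to $r(h)$.
By the divisor bound, any non-zero frequency arises from $O(X^\eps)$ triples $(h,x,x')$. The
second assertion now follows from Parseval's identity and Cauchy's inequality.
\end{proof}

\begin{lemma}\label{lemma5.2}
When $q=q_i$ with $0\le i\le m$, one has
\begin{equation}\label{5.2}
\int_{U_q\ge2}(1+U^2)\d\alp\d\bet\ll\frac{X^\eps}{Jq}.
\end{equation}
Also, when $\nu\ge2$, one has
\begin{equation}\label{5.3}
\nu^2\mes\{(\alp,\bet):U\ge\nu\}\ll\frac{X^\eps P}{J\nu}.
\end{equation}
\end{lemma}

\begin{proof}
The function $U_q$ is invariant under translation by $q^{-1}\dbZ^2$. By Lemma \ref{lemma4.1}
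and Minkowski's inequality in $j$, the average of $U^2$ over these translations is at most
$3^mU_q^2$. The left hand side of (\ref{5.2}) is therefore
$$\ll\int_{U_q\ge2}U_q^2\d\alp\d\bet\le4\int(U_q-1)^2\d\alp\d\bet=
4\sum_{\substack{h\ne0\\ q\mid h}}r(h),$$
and (\ref{5.2}) follows from (\ref{3.5}).

In proving (\ref{5.3}) we may suppose that $\nu\le X+1$. Let $q$ be the largest of the $q_i$
not exceeding $\nu/2$. Since $q_m>X$, we have $q>\nu/(4P)$. Cauchy's inequality gives
$U\le qU_q$, so that $U_q\ge2$ whenever $U\ge\nu$. Now apply (\ref{5.2}).
\end{proof}

The following lemma describes the large values of $U$ on lines of constant $\alp$. It will be
applied with two different choices of the parameter $H$.

\begin{lemma}\label{lemma5.3}
Suppose that $\nu\ge2$ and $0<H\le J\nu^2/32$. Then there is a set $\grB\subseteq[0,1)$ and a
non-negative function $D$, with
$$\mes(\grB)\ll\frac{X^\eps H}{J^2\nu^4}\quad\text{and}\quad
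\int D(\alp)^2\d\alp\ll\frac{X^\eps}{J^2H},$$
such that whenever $\alp\notin\grB$, one has
$$\nu^2\mes\{\bet:U(\alp,\bet)\ge\nu\}\le16/J+D(\alp).$$
\end{lemma}

\begin{proof}
Call a non-zero integer $h$ popular if $r(h)>1/(JH)$. By (\ref{3.4}), at most $H$ integers are
popular. Using (\ref{5.1}), write $U-1=G^++G^-$, where $G^+$ is the contribution of the popular
integers. Put
$$W(\alp)=\sum_{h\text{ popular}}\frac{|G_h(\alp)|^2}{r(h)}\quad\text{and}\quad
\grB=\{\alp:W(\alp)\ge J\nu^2/16\}.$$
By Lemma \ref{lemma5.1}, the function $W$ has mean at most $H$ and variance $O(X^\eps H)$.
Since $H\le J\nu^2/32$, Chebyshev's inequality gives the stated bound for $\mes(\grB)$.

Suppose that $\alp\notin\grB$. Then Cauchy's inequality and (\ref{3.4}) show that
$|G^+|^2\le W/J<\nu^2/16$ for every $\bet$. If $U\ge\nu$, we must therefore have
$|G^-|\ge\nu/4$. By Parseval's identity in $\bet$, it follows that
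$$\nu^2\mes\{\bet:U\ge\nu\}\le16\sum_{h\text{ unpopular}}|G_h(\alp)|^2\le16/J+D(\alp),$$
where
$$D(\alp)=16\biggl|\sum_{h\text{ unpopular}}\bigl(|G_h(\alp)|^2-r(h)\bigr)\biggr|.$$
The sum of $r(h)^2$ over unpopular $h$ is at most $1/(J^2H)$, so Lemma \ref{lemma5.1} gives the
required bound for $D$.
\end{proof}

\section{The contribution of the rows and columns}
We are now able to bound the set of large values of $F$ at which one of the means $U_q$ and
$V_q$ is also large. The essential feature of the estimate is that $J$ has disappeared from it.

\begin{lemma}\label{lemma6.1}
Suppose that $\lam\ge1$, and that $q=q_i\ge\lam P^{-2}$. Then
$$\mes\bigl\{\bfalp:|F|\ge\lam\ \text{and}\ \max\{U_q,V_q\}\ge2\bigr\}\ll
X^\eps P^2\lam^{-5}.$$
\end{lemma}

\begin{proof}
By symmetry it suffices to consider the points with $V_q\ge2$. Let $\nu\ge64$ be a power of
$2$. Denote by $\grY_\nu$ the set of $(\alp,\gam)$ with $V_q\ge2$ and $\nu/2<V\le\nu$, the
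condition $V>\nu/2$ being dropped when $\nu=64$. Only $O(\log X)$ of these sets are non-empty.
It therefore suffices to fix $\nu$ and to bound the measure of
$$\grE=\{\bfalp:|F|\ge\lam\ \text{and}\ (\alp,\gam)\in\grY_\nu\}.$$

We begin with the variable $\gam$. Put
$\Theta(\alp)=\nu^2\mes\{\gam:(\alp,\gam)\in\grY_\nu\}$. Since $\nu^2\ll1+V^2$ on $\grY_\nu$,
it follows from (\ref{5.2}) that
\begin{equation}\label{6.1}
\int\Theta\d\alp\ll\frac{X^\eps}{Jq}\le\frac{X^\eps P^2}{J\lam}.
\end{equation}
We claim that in addition
\begin{equation}\label{6.2}
\int\Theta^2\d\alp\ll\frac{X^\eps P}{J^2\nu}.
\end{equation}
When $\nu=64$, we have $\Theta\ll\int(V_q-1)^2\d\gam\le\int(V-1)^2\d\gam$, and (\ref{6.2})
follows from (\ref{5.1}), Lemma \ref{lemma5.1} and (\ref{3.4}). When $\nu\ge128$, apply Lemma
\ref{lemma5.3} to $V$ at the level $\nu/2$, with $H=\nu$. Since $\int V\d\gam=1$, we have
$\Theta\le2\nu$, so the exceptional set contributes $O(X^\eps J^{-2}\nu^{-1})$. Elsewhere
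$\Theta\le64/J+4D$, whence $\Theta^2\ll\Theta/J+D^2$. By (\ref{5.3}), we have
$\int\Theta\d\alp\ll X^\eps P/(J\nu)$, while $\int D^2\d\alp\ll X^\eps/(J^2\nu)$. This confirms
(\ref{6.2}).

We turn to the variable $\bet$. Put $\Lam=\lam^2/(4\nu)$, and fix $(\alp,\gam)\in\grY_\nu$.
Parseval's identity and the case $q=1$ of (\ref{3.3}) give $\int|F|^2\d\bet\le4\nu$. Hence the
set of $\bet$ with $|F|\ge\lam$ has measure at most $1/\Lam$. On this set (\ref{3.2}) shows
that $U+1\ge2\Lam/J$, and when $\Lam\ge32J$ this implies that $U\ge\Lam/J$. Accordingly, define
$$\Xi(\alp)=\begin{cases}\Lam,&\text{when $\Lam<32J$,}\\
\min\bigl\{\Lam,\ \Lam^2\mes\{\bet:U(\alp,\bet)\ge\Lam/J\}\bigr\},&\text{when $\Lam\ge32J$.}
\end{cases}$$
Then
\begin{equation}\label{6.3}
\mes(\grE)\le(\Lam\nu)^{-2}\int\Xi\Theta\d\alp=16\lam^{-4}\int\Xi\Theta\d\alp.
\end{equation}

We claim that there is a non-negative function $\Xi_1$ with
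\begin{equation}\label{6.4}
\Xi\le32J+\Xi_1\quad\text{and}\quad\int\Xi_1^2\d\alp\ll X^\eps J^2/\Lam.
\end{equation}
When $\Lam<32J$, take $\Xi_1=0$. Otherwise, Lemma \ref{lemma5.3} applies to $U$ at the level
$\Lam/J$, with $H=\Lam$. The exceptional set has measure $O(X^\eps J^2\Lam^{-3})$, and there we
take $\Xi_1=\Lam$. Elsewhere $\Xi\le16J+J^2D$, and we take $\Xi_1=J^2D$. Both parts contribute
$O(X^\eps J^2/\Lam)$ to the integral in (\ref{6.4}).

On combining (\ref{6.1}), (\ref{6.2}) and (\ref{6.4}) through Schwarz's inequality, we obtain
$$\int\Xi\Theta\d\alp\ll X^\eps\bigl(P^2\lam^{-1}+P^{1/2}(\Lam\nu)^{-1/2}\bigr)\ll
X^\eps P^2\lam^{-1}.$$
The lemma now follows from (\ref{6.3}).
\end{proof}

\section{The generic contribution}
We first examine the differences of points on the surface. When $\bfn=(x,y)$, one has
\begin{equation}\label{7.1}
4\bigl(C(\bfn+\bfh)-C(\bfn)\bigr)=3Q(\bfn,\bfh)+C(\bfh),
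\end{equation}
where
$$Q(\bfn,\bfh)=h_1(2x+h_1)^2+\sig h_2(2y+h_2)^2.$$
We use the classical fact that, for non-zero integers $a,b,c$, the equation $au^2+bv^2=c$ has
$O((|abc|Y)^\eps)$ solutions with $1\le u,v\le Y$ (see \cite[Lemma 3.5]{VW}). The next lemma
deals with the case in which $Q$ vanishes.

\begin{lemma}\label{lemma7.1}
For each $\bfn\in\calB$, there are $O(X^\eps)$ vectors $\bfh$ with $\bfn+\bfh\in\calB$,
$h_1h_2\ne0$ and $Q(\bfn,\bfh)=0$.
\end{lemma}

\begin{proof}
The integers $2x+h_1$ and $2y+h_2$ are positive. Write them as $tk$ and $tl$, with $k$ and $l$
positive and coprime, and put $N=k^3+\sig l^3$. The equation $Q=0$ becomes
\begin{equation}\label{7.2}
tN=2(xk^2+\sig yl^2).
\end{equation}
If $N=0$, then $\sig=-1$ and $k=l=1$, whence $x=y$. This is impossible for $\bfn\in\calB$, so
$N\ne0$. By (\ref{7.2}), the integer $N$ divides $8(x^3k^6+\sig y^3l^6)$. Since
$l^6\equiv k^6\mmod N$ and $(k,N)=1$, it divides $8C(\bfn)$, which is non-zero. There are thus
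$O(X^\eps)$ choices for $N$, and for its divisor $k+\sig l$. These leave at most two choices
for $(k,l)$, and then (\ref{7.2}) determines $t$.
\end{proof}

Suppose now that $P^2\le\lam\le X+1$, and put $\theta=P^4\lam^{-2}$, so that $\theta\le1$. By
the {\it mass} of a residue class in $\dbZ^2$ we mean the sum of $|\gra_\bfn|^2$ over the points
$\bfn\in\calB$ in that class. Let $i_0$ be the least index with $q_{i_0}\ge\lam P^{-2}$. For
$i_0\le i\le m$, let $\calC_i$ be the set of classes modulo $q_i$ that have mass at most
$\theta$ and, if $i>i_0$, lie in a class modulo $q_{i-1}$ of mass exceeding $\theta$. Fewer than
$1/\theta$ classes to any one modulus have mass exceeding $\theta$, and
$q_{i_0}^2\le4P^2/\theta$. Hence
\begin{equation}\label{7.3}
|\calC_i|\le4P^2/\theta\qquad(i_0\le i\le m).
\end{equation}

The classes in the sets $\calC_i$ are pairwise disjoint. Since $q_m>X$, a point of $\calB$
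belonging to none of them has $|\gra_\bfn|^2>\theta$. Such points contribute at most
$\theta^{-1/2}\le\lam/4$ to $F$. Let $F_i$ be the contribution to $F$ of the classes
$\bfc\in\calC_i$ with $(C(\bfc),q_i)=1$, and let $F^*$ be the total contribution of the
remaining classes in the sets $\calC_i$. Then
\begin{equation}\label{7.4}
|F|\le\lam/4+|F^*|+\sum_{i=i_0}^m|F_i|.
\end{equation}

\begin{lemma}\label{lemma7.2}
Suppose that $i_0\le i\le m$, and write $q=q_i$. Then
$$\mes\bigl\{\bfalp:|F_i|\ge\lam/(2m+2)\ \text{and}\ \max\{U_q,V_q\}<2\bigr\}\ll
X^\eps P^3\lam^{-5}.$$
\end{lemma}

\begin{proof}
Denote the set in question by $\grE$. Let $\calC$ be the set of classes occurring in $F_i$, let
$F_\bfc$ be the contribution to $F$ of the class $\bfc$, and put
$S=\sum_{\bfc\in\calC}|F_\bfc|^2$. By Cauchy's inequality and (\ref{7.3}), we have
\begin{equation}\label{7.5}
S\gg\lam^2\theta P^{-2}=P^2\qquad(\bfalp\in\grE).
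\end{equation}

Expand $S$ as a sum over pairs of points $\bfn$, $\bfn+\bfh$ in a common class of $\calC$. The
terms with $h_1=0$ form a sum of squares, each of which occurs in (\ref{3.3}). They therefore
contribute at most $2V_q+2$. Similarly, the terms with $h_2=0$ contribute at most $2U_q+2$. The
terms with $\bfh=\mathbf0$, which we have counted twice, are non-negative. Thus on $\grE$ the
terms with $h_1h_2=0$ contribute at most $12$.

The conditions $h_1h_2\ne0$ and $Q(\bfn,\bfh)=0$ are symmetric in the two points. By Lemma
\ref{lemma7.1} and the inequality $2|zz'|\le|z|^2+|z'|^2$, the terms satisfying them contribute
$O(X^\eps)$. Let $T$ be the sum of the remaining terms, which is real. We have shown that
$S\le T+O(X^\eps)$ on $\grE$. In view of (\ref{7.5}), it follows that
\begin{equation}\label{7.6}
\grE\subseteq\{\bfalp:S\le2T\}.
\end{equation}

By (\ref{7.1}), the frequency of a term of $T$ determines $\bfh$ and $Q(\bfn,\bfh)$. Since
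$h_1h_2Q(\bfn,\bfh)\ne0$, each frequency arises from $O(X^\eps)$ terms. Moreover, each class in
$\calC$ has mass at most $\theta$. Consequently
$$\int T^2\d\bfalp\ll X^\eps\sum_{\bfc\in\calC}
\biggl(\sum_{\substack{\bfn\in\calB\\ \bfn\equiv\bfc\mmod q}}|\gra_\bfn|^2\biggr)^2\le
X^\eps\theta.$$

Both $S$ and $T$ are invariant under translation by $q^{-1}\dbZ^3$, whereas translation by
$(a,b_1,b_2)/q$ multiplies $F_\bfc$ by $e_q(aC(\bfc)+\bfb\cdot\bfc)$. Averaging over these
translations, we deduce from Lemma \ref{lemma4.2} and (\ref{7.3}) that
$$\int_{S\le2T}|F_i|^4\d\bfalp\ll X^\eps|\calC|^{1/2}\int_{S\le2T}S^2\d\bfalp\ll
X^\eps P\theta^{1/2}=X^\eps P^3\lam^{-1}.$$
The lemma follows on recalling (\ref{7.6}).
\end{proof}

We can now complete the proof of (\ref{1.3}). By (\ref{3.6}), the weights in $F^*$ have squared
norm $O(P^{-1}\log P)$. The definition of $\grC$ therefore gives
$$\mes\{\bfalp:|F^*|\ge\lam/4\}\ll\grC P^{-2}\lam^{-5}.$$
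If $|F|\ge\lam$ and $|F^*|<\lam/4$, then (\ref{7.4}) shows that $|F_i|\ge\lam/(2m+2)$ for some
$i\ge i_0$. Since $q_i\ge\lam P^{-2}$, the point $\bfalp$ then lies in one of the sets
estimated in Lemmata \ref{lemma6.1} and \ref{lemma7.2}. Hence
$$\mes\{\bfalp:|F|\ge\lam\}\ll\bigl(X^\eps P^3+\grC P^{-2}\bigr)\lam^{-5}\qquad
(P^2\le\lam\le X+1).$$
But $|F|\le X+1$, and so a dyadic summation yields
$$\int|F|^5\d\bfalp\ll P^{10}+\bigl(X^\eps P^3+\grC P^{-2}\bigr)\log X.$$
This bound is uniform over balanced matrices, whence Lemma \ref{lemma3.1} shows that
$\grC\ll P^{11}+\grC P^{-1}$. The number $\grC$ is finite and $X$ is large, so
$\grC\ll P^{11}=X^{11\del}$. Since $\del$ is arbitrary, this proves (\ref{1.3}).

\section{The higher moments}
The deduction of (\ref{1.4}) follows the method of Bourgain \cite{Bou89}, with the variables
$\bet$ and $\gam$ treated separately from $\alp$. We return to the notation (\ref{1.1}), and
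suppose that $\|\gra\|=1$ and $s>5$. Choose an integer $l\ge2$ with
$$p=5+\frac3{l-1}<s,$$
and put $\eta=1/(100l)$. By (\ref{1.3}), the set on which $|F|\le X^{1-\eta}$ contributes
$O(X^{(1-\eta)(s-5)+\eps})$ to $I_s(\gra)$, and this is acceptable. Since $|F|\le3X$, it
suffices to show that when $1/3\le K\le X^\eta$ and $\lam=X/K$, the set
$\grE=\{\bfalp:|F|\ge\lam\}$ satisfies
\begin{equation}\label{8.1}
\mes(\grE)\ll K^{p+\eps}X^{-5}.
\end{equation}
Indeed, (\ref{1.4}) then follows by summing over dyadic values of $K$.

Write $f(\alp,\bet)=\sum_{|x|\le X}e(\alp x^3+\bet x)$ and
$f^*(\alp)=\sup_\bet|f(\alp,\bet)|$. We need two estimates, recorded in \cite[\S\S4--7]{BW}. If
$(a,q)=1$, $q\le X^{1/9}$ and $|\alp-a/q|\le X^{1/9-3}$, then \cite[Theorem 3]{BR} and
\cite[Theorems 7.1 and 7.3]{Vau} give
$$f^*(\alp)\ll q^\eps X\bigl(q+X^3|q\alp-a|\bigr)^{-1/3}+X^{1/9}.$$
If there is no such approximation, then Weyl's inequality gives
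$f^*(\alp)\ll X^{35/36+\eps}$.

Put $R=c(1+K)^4$, where $c$ is a large constant, so that $R^l\le X^{1/20}$. Let $\grN$ be the
set of real $\alp$ for which $q+X^3|q\alp-a|\le R$ for some coprime $a$ and $q\ge1$. When
$\alp\notin\grN$, these estimates give $f^*(\alp)\ll XR^{-1/4}$, and hence
\begin{equation}\label{8.2}
f^*(\alp)^2\le\lam^2/2\qquad(\alp\notin\grN).
\end{equation}

To describe $f^*$ on $\grN$, define
$$\Phi(\xi)=\sum_Z\frac1Z\biggl|\frac1{M_Z}\sum_{n=1}^{M_Z}e(n\xi)\biggr|^2\quad\text{and}\quad
\kappa(\alp)=\sum_{q\le R}\frac1q\sum_{a=1}^q\Phi(\alp-a/q).$$
Here $Z$ runs over the powers of $2$ with $1\le Z\le2R$, and $M_Z=\lfloor X^3/(2Z)\rfloor$.
Then $\Phi(\xi)\gg(1+X^3|\xi|)^{-1}$ for $|\xi|\le RX^{-3}$, so that
\begin{equation}\label{8.3}
f^*(\alp)^2\ll R^\eps X^2\kappa(\alp)^{2/3}\qquad(\alp\in\grN).
\end{equation}
The Fourier coefficient $\widehat\kappa(n)$ vanishes for $|n|>X^3$. For other $n$, it is at
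most $O(X^{-3}\log R)$ times the number of $q\le R$ dividing $n$. Thus
\begin{equation}\label{8.4}
\sum_n|\widehat\kappa(n)|^l\ll R^\eps X^{-3l}\sum_{d_1,\ldots,d_l\le R}
\biggl(\frac{X^3}{[d_1,\ldots,d_l]}+1\biggr)\ll R^\eps X^{3-3l}.
\end{equation}

Let $\phi=\overline F/|F|$ on $\grE$, and $\phi=0$ elsewhere. Write $\mu(\alp)$ for the measure
of the set of $(\bet,\gam)$ with $\bfalp\in\grE$. We have
$\lam\mes(\grE)\le\int F\phi\d\bfalp$, so Cauchy's inequality gives
$$\lam^2\mes(\grE)^2\le\iint B(\alp,\alp')\d\alp\d\alp',$$
where
$$B(\alp,\alp')=\int\phi(\bfalp)\overline{\phi(\bfalp')}f(\alp-\alp',\bet-\bet')
f(\alp-\alp',\gam-\gam')\d\bet\d\gam\d\bet'\d\gam'.$$
With $\mu=\mu(\alp)$ and $\mu'=\mu(\alp')$, the trivial estimate and Bessel's inequality show
that
$$|B(\alp,\alp')|\le\min\bigl\{f^*(\alp-\alp')^2\mu\mu',\ (\mu\mu')^{1/2}\bigr\}.$$
By (\ref{8.2}), the pairs with $\alp-\alp'\notin\grN$ contribute at most
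$\frac12\lam^2\mes(\grE)^2$. For the other pairs we take a geometric mean of the two bounds,
giving weight $\vartheta=3l/(5l-2)$ to the first. By (\ref{8.3}), this yields
$$\lam^2\mes(\grE)^2\ll R^\eps X^{2\vartheta}\iint\kappa(\alp-\alp')^{2\vartheta/3}
(\mu\mu')^{(1+\vartheta)/2}\d\alp\d\alp'.$$

Put $\psi=\mu^{(l+1)/(2l)}$. By the choice of $\vartheta$, the last integrand is equal to
$$\bigl(\kappa(\alp-\alp')\psi(\alp)\psi(\alp')\bigr)^{2\vartheta/3}
(\mu\mu')^{1-2\vartheta/3}.$$
The inequalities of H\"older and Hausdorff--Young, together with (\ref{8.4}), show that
\begin{align*}
\iint\kappa(\alp-\alp')\psi(\alp)\psi(\alp')\d\alp\d\alp'&\le
\|\widehat\kappa\|_l\|\widehat\psi\|_{2l/(l-1)}^2\\
&\ll R^\eps X^{3/l-3}\mes(\grE)^{(l+1)/l}.
\end{align*}
One more application of H\"older's inequality therefore delivers the bound
$$\lam^2\mes(\grE)^2\ll R^\eps X^{2\vartheta/l}\mes(\grE)^{1+\vartheta}.$$
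Since $2/(1-\vartheta)=p$ and $p\vartheta/l=p-5$, we conclude that
$\mes(\grE)\ll R^\eps\lam^{-p}X^{p-5}$. This is (\ref{8.1}), and the proof of Theorem
\ref{theorem1.1} is complete.

\end{document}
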